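# The average size of Selmer groups in the Grothendieck ring of varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhargava and Shankar proved that, for $n=2,3,4,5$, the $n$-Selmer group of an elliptic curve over $\mathbf Q$ has on average $\sigma(n)$ elements, where $\sigma(n)$ is the sum of the divisors of $n$. Over $\mathbf C(t)$, the Selmer groups of the elliptic curves of height $d$ with squarefree discriminant are the fibres of a finite cover of the space of Weierstrass equations. We place one singular fibre at infinity and show, for the same values of $n$, that the class of this cover divided by the class of its base tends to $\sigma(n)$. The limit is taken in the Grothendieck ring of varieties completed with respect to dimension, and comes with a power-saving error term. We deduce the leading coefficients of the Hodge–Deligne polynomial of the whole Selmer space, in a range which grows linearly with $d$. The proof combines motivic Euler products with a computation of the class of the space of smooth genus one models, and with a bound on unstable bundles which treats the four values of $n$ at once.

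## 1. Introduction

### 1.1. Selmer groups in the arithmetic setting

The $n$-Selmer group of an elliptic curve over a global field classifies its everywhere locally soluble $n$-coverings. When elliptic curves are ordered by height, its average size is expected to be $\sigma(n)=\sum_{m\mid n}m$ (see [PR], [BS3]). Over $\mathbf Q$, Bhargava and Shankar proved this for $n=2,3,4,5$ in [BS1]–[BS4].

Their method represents a Selmer element by a *genus one model*: a binary quartic form, a ternary cubic form, a pair of quaternary quadratic forms, or an alternating $5\times5$ matrix of linear forms. In each case the models form a representation $V$ of a semisimple group $G$. One counts integral orbits, shows that the cusp of the fundamental domain contains few elements of exact order $n$, and sieves. The elements of exact order $n$ then contribute the Tamagawa number of $G$, which is $n$.

### 1.2. Selmer groups over function fields

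Over function fields of curves over finite fields, the case $n=3$ was studied by de Jong [dJ] and the case $n=2$ by Ho, Le Hung and Ngô [HLN]. In this setting Selmer elements have a moduli space, and the problem is to count its points. Landesman [La] constructed these *Selmer spaces* for general $n$ and showed that they have $\sigma(n)$ geometric components dominating the space of equations. For families of quadratic twists, Ellenberg and Landesman [EL] proved homological stability for the analogous spaces.

One may ask for much finer information, namely for the class of the Selmer space in the Grothendieck ring of varieties $\mathrm{KVar}_{\mathbf C}$. Let $\mathbf L$ be the class of the affine line, and let $\widehat{\mathscr M}$ be the completion of $\mathrm{KVar}_{\mathbf C}[\mathbf L^{-1}]$ for the dimensional filtration. We write $O(\mathbf L^m)$ for an element of the closed subgroup generated by the classes $[X]\mathbf L^{-i}$ with $\dim X-i\le m$.

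**Problem 1.** *As the height goes to infinity, does the class of the $n$-Selmer space, divided by the class of the space of Weierstrass equations, converge to $\sigma(n)$ in $\widehat{\mathscr M}$?*

Questions of this kind were put forward by Vakil and Wood [VW]. The corresponding problem for Bhargava's counts of number fields of degree at most $5$ was solved by Landesman, Vakil and Wood [LVW]. To our knowledge, no case of Problem 1 was known. Neither point counts nor homological stability would answer it, since they do not control the dimensional filtration. For instance, they do not exclude cohomology classes of type $(p,0)$ with $p$ equal to the dimension of the space.

### 1.3. Main result

**Setting 1.** For $d\ge1$, let
$$\mathscr W_d\subset H^0(\mathbf P^1,\mathcal O(4d))\times H^0(\mathbf P^1,\mathcal O(6d))$$
be the open set of pairs $(A,B)$ such that $\Delta=4A^3+27B^2$ has $12d$ distinct zeroes. Let $\mathscr S_{n,d}\to\mathscr W_d$ be the finite étale cover whose fibre above $(A,B)$ is the $n$-Selmer group of the curve $y^2=x^3+Ax+B$ over $\mathbf C(t)$. Let $\mathscr W_d^\infty\subset\mathscr W_d$ be the locus where $\Delta$ vanishes at infinity. A superscript $\infty$ will always denote restriction to this locus.

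Every point of $\mathscr W_d$ can be moved into $\mathscr W_d^\infty$ by a change of coordinate on $\mathbf P^1$. Passing to $\mathscr W^\infty_d$ therefore amounts to marking one singular fibre.

**Theorem 1.** *Let $n\in\{2,3,4,5\}$. There exists $\epsilon>0$ such that, for all sufficiently large $d$, the class $[\mathscr W_d^\infty]$ is invertible in $\widehat{\mathscr M}$ and*
$$\frac{[\mathscr S_{n,d}^\infty]}{[\mathscr W_d^\infty]}=\sigma(n)+O(\mathbf L^{-\epsilon d}).$$

There is also a statement without a marked fibre. Let $\mathscr S^*_{n,d}\subset \mathscr S_{n,d}$ be the open and closed locus of elements of exact order $n$. A Selmer element determines a principal bundle on $\mathbf P^1$, and the framings of this bundle at infinity form a $G$-torsor $\mathscr S^{\rm fr}_{n,d}\to\mathscr S^*_{n,d}$ (see section 4.2).

**Theorem 2.** *Let $n\in\{2,3,4,5\}$. There exists $\epsilon>0$ such that, for all sufficiently large $d$,*
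$$\frac{[\mathscr S_{n,d}^{\rm fr}]}{[G]\,[\mathscr W_d]}=n+O(\mathbf L^{-\epsilon d}),$$
*and the same holds after restriction to $\mathscr W_d^\infty$.*

We will see that $[\mathscr W_d]\mathbf L^{-10d-2}$ converges to the motivic Euler product
$$\mathfrak c(\mathbf L)=\prod_{x\in\mathbf P^1}(1-2\mathbf L^{-2}+\mathbf L^{-3})\in\mathbf Z[[\mathbf L^{-1}]].$$

**Corollary 3.** *Let $n\in\{2,3,4,5\}$. There exists $\epsilon>0$ such that, for all sufficiently large $d$, the Hodge–Deligne polynomial $HD(\mathscr S_{n,d})$ and the series $\sigma(n)(uv)^{10d+2}\mathfrak c(uv)$ have the same coefficient of $u^pv^q$ whenever $\max(p,q)>(10-\epsilon)d$.*

The marked fibre in Theorem 1 makes the torsor of framings Zariski locally trivial. Without it, this torsor may carry a Brauer class, and we do not determine the limit of $[\mathscr S_{n,d}]/[\mathscr W_d]$ itself beyond its Hodge–Deligne realisation. We make no claim for $n\ge6$.

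### 1.4. Sketch of proof

As in [dJ] and [HLN], a Selmer element is a bundle on $\mathbf P^1$ together with a section of the associated bundle with fibre $V$, subject to local conditions. As in [LVW], we sieve the sections of each bundle and then sum over bundles. The sieve, recalled in section 2, produces a motivic Euler product in the sense of Bilu [Bi].

The first difficulty is to compute the local factor. Over a finite field this follows from Lang's theorem, for which there is no substitute here because $G$ is not special. In section 3 we use Hesselink's stratification and Luna's slice theorem to show that the local factor is a series in $\mathbf L^{-1}$. Its value can then be read off from cohomology.

The second difficulty is the cusp, which consists of very unstable bundles. In the arithmetic setting it is handled by a case analysis which becomes long for $n=5$. In section 5 we give a geometric argument instead. If a very unstable bundle occurs in small codimension, we obtain a rational point on a finite Hessenberg variety. For an element of exact order $n$, monodromy excludes such a point.

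## 2. Grothendieck rings and motivic Euler products

This section collects the general results on classes of varieties that we need. All varieties are over $\mathbf C$.

### 2.1. Notation

The Hodge–Deligne polynomial extends continuously to $\widehat{\mathscr M}$. It sends an element $O(\mathbf L^m)$ to a series in monomials $u^pv^q$ with $p,q\le m$. In particular, $\mathscr T=\mathbf Z((\mathbf L^{-1}))$ is a subring of $\widehat{\mathscr M}$ on which $HD$ is injective.

Algebraic stacks of finite type with affine stabilisers have classes in $\widehat{\mathscr M}$. These classes are multiplicative in vector bundles and in torsors under special groups ([BD], [Ek]). A connected linear group is special if the derived group of its reductive quotient is a product of groups $\mathrm{SL}_r$.

### 2.2. Euler products

For a variety $X$ and a power series $f(s)$ with constant term $1$, we denote by $\prod_{x\in X}f(s)$ the motivic Euler product of [Bi, Chapter 3]. Since all the factors are equal, it coincides with the power $f(s)^{[X]}$ of [GLM] (see also [BH]). It is multiplicative in $f$, it commutes with the substitutions $s\mapsto\mathbf L^as$, and
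$$\prod_{x\in\mathbf A^1}(1-\mathbf L^as^b)=1-\mathbf L^{a+1}s^b .$$
It extends continuously to series with coefficients in $\widehat{\mathscr M}$, because the $j$-th symmetric power of a class of dimension at most $m$ has dimension at most $jm$.

Let $\mu=(\mu_1,\dots,\mu_l)$ be a finite, possibly empty, sequence of positive integers, with length $l(\mu)=l$ and sum $|\mu|$. For a constructible set $Y$, let $C_\mu(Y)$ be the space of sequences of disjoint subsets of $\mathbf A^1$ of cardinalities $\mu_1,\dots,\mu_l$, each point carrying a label in $Y$. By [Bi, Chapter 3],
$$\prod_{x\in\mathbf A^1}(1-[Y]s)=\sum_\mu(-1)^{l(\mu)}[C_\mu(Y)]s^{|\mu|}.\tag{2.1}$$

Let $\Phi:1+\mathbf L^{-2}\mathbf Z[[\mathbf L^{-1}]]\to1+\mathbf L^{-1}\mathbf Z[[\mathbf L^{-1}]]$ be the continuous group morphism such that $\Phi(1-\mathbf L^{-a})=1-\mathbf L^{1-a}$. For $\beta\in\mathbf L^{-2}\mathbf Z[[\mathbf L^{-1}]]$, the series $1-\beta s$ is a product of integral powers of terms $1-\mathbf L^{-a}s^b$ with $a\ge2b$. Therefore
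$$\Big(\prod_{x\in\mathbf A^1}(1-\beta s)\Big)\Big|_{s=1}=\Phi(1-\beta).\tag{2.2}$$
We put $\delta=1-2\mathbf L^{-2}+\mathbf L^{-3}$. The constant of the introduction is $\mathfrak c(\mathbf L)=\delta\,\Phi(\delta)$.

### 2.3. A sieve

The following is a case of the sieve of [VW] and [BH]. We include the proof because we need a uniform error term.

**Lemma 2.1.** *Let $m\ge1$ and let $\mathcal F=\bigoplus_{i=1}^N\mathcal O(a_i)$ with all $a_i\ge2m+1$. Use the standard trivialisations over $\mathbf A^1$ and at infinity to view $1$-jets of sections as elements of $\mathbf C^{2N}$. Let $\Omega,\Omega_\infty\subset\mathbf C^{2N}$ be constructible sets, and assume that $\omega=[\Omega]\mathbf L^{-2N}$ lies in $1+\mathbf L^{-2}\mathbf Z[[\mathbf L^{-1}]]$. Let $U\subset H^0(\mathcal F)$ be the set of sections whose jet lies in $\Omega$ at every point of $\mathbf A^1$ and in $\Omega_\infty$ at infinity. Then*
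$$[U]\mathbf L^{-h^0(\mathcal F)}=[\Omega_\infty]\mathbf L^{-2N}\,\Phi(\omega)+O(\mathbf L^{-m}).$$

*Proof.* Let $Y$ be the complement of $\Omega$. Applying $HD$ shows that $Y$ has codimension at least $2$. We consider only sections satisfying the condition at infinity. Call a point of $\mathbf A^1$ *bad* for a section if the jet at that point lies in $Y$.

Let $I_\mu$ be the set of sections equipped with disjoint sets of bad points of cardinalities $\mu_1,\dots,\mu_l$. If $|\mu|\le m$, jets can be prescribed arbitrarily at these points and at infinity. Thus $I_\mu$ is an affine bundle over $\Omega_\infty\times C_\mu(Y)$, and
$$[I_\mu]=\mathbf L^{h^0(\mathcal F)-2N(|\mu|+1)}[\Omega_\infty][C_\mu(Y)].$$
For every $\mu$, the right-hand side is $O(\mathbf L^{h^0(\mathcal F)-|\mu|})$.

Consider $\sum_{|\mu|<m}(-1)^{l(\mu)}[I_\mu]$. The sections with no bad point contribute $[U]$.

Above the sections with exactly $j$ bad points, where $0<j<m$, forgetting the last subset is a bijective morphism from the configurations with $|\mu|=j$ to those with $|\mu|<j$. It changes the sign, so these sections contribute $0$.

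The part of $I_\mu$ lying above sections with at least $m$ bad points is an image of $I_{(1,\dots,1)}$, with $m$ entries. It therefore has dimension at most $h^0(\mathcal F)-m$. We conclude by (2.1) and (2.2). ∎

### 2.4. Two sources of classes in $\mathscr T$

The next argument is used to count points in [CP].

**Lemma 2.2.** *The nullcone of a representation of a connected reductive group $H$ has class in $\mathbf Z[\mathbf L]$.*

*Proof.* By Hesselink's theorem [He], the complement of the origin in the nullcone is a finite disjoint union of locally closed subsets isomorphic to
$$H\times^P\big((N\setminus\mathcal N)\times N'\big).$$
Here $P$ is a parabolic subgroup, $N$ and $N'$ are vector spaces, and $\mathcal N$ is the nullcone of $N$ under a connected reductive group of smaller rank. The map $H\to H/P$ is Zariski locally trivial and $[H/P]\in\mathbf Z[\mathbf L]$. We conclude by induction on the rank. ∎

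Let $D_n$ be the dihedral group of order $2n$, acting on the $n$ vertices of a polygon, and put $T=\mathbf G_m^n$. Let $N$ be a representation of $T\rtimes D_n$. For a set $\Sigma$ of weights of $T$ on $N$, the *weight stratum* $N^\circ_\Sigma$ consists of the vectors whose non-zero components are exactly those with weights in $\Sigma$.

**Lemma 2.3.** *If $Y\subset N$ is a $D_n$-stable union of weight strata, the quotient stack $Y/(T\rtimes D_n)$ has class in $\mathscr T$.*

*Proof.* We first show that $[B\Gamma]=1$ for every subgroup $\Gamma\subset D_n$. For abelian groups this follows from the Kummer sequence. A non-abelian dihedral group acts on $\mathbf A^2$ as a reflection group, with quotient variety $\mathbf A^2$. Each orbit of mirrors, deprived of the origin, contributes $\mathbf L-1$ both to the quotient variety and to the quotient stack, because the stabiliser of a mirror is abelian. Hence $(\mathbf L^2-1)[B\Gamma]=\mathbf L^2-1$.

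Next, let $S$ be a non-empty finite $\Gamma$-set. Decomposing $\mathbf A^S$ into orbits of $\mathbf G_m^S\rtimes\Gamma$ gives
$$(\mathbf L^{|S|}-1)\,[B(\mathbf G_m^S\rtimes\Gamma)]=\sum_{S'}[B(\mathbf G_m^{S'}\rtimes\Gamma_{S'})].$$
Here $S'$ runs over the proper subsets of $S$ modulo $\Gamma$, and $\Gamma_{S'}$ is the stabiliser of $S'$. By induction on $|S|$, all these classes lie in $\mathscr T$.

Finally, suppose that $\Gamma$ stabilises $\Sigma$, and let $e$ be the sum of the dimensions of the corresponding weight spaces. Then
$$\mathbf L^e\,[B(T\rtimes\Gamma)]=\sum_{\Sigma'}[N^\circ_{\Sigma'}/(T\rtimes\Gamma_{\Sigma'})],$$
where $\Sigma'$ runs over the subsets of $\Sigma$ modulo $\Gamma$. Induction on $|\Sigma|$ finishes the proof. ∎

## 3. Genus one models

From now on $n\in\{2,3,4,5\}$. We recall the representations attached to genus one curves, describe their regular loci, and compute the local densities.

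### 3.1. The representations

Let $E$ be a vector space with basis $x_1,\dots,x_n$, and let $F$ be a second vector space. The following table defines a representation $V$ of $\mathcal G=\mathrm{GL}(F)\times\mathrm{GL}(E)$, a character $\chi$, and a central subgroup $Z\simeq\mathbf G_m$.

| $n$ | $\dim F$ | $V$ | $\chi(h,g)$ | $Z$ |
|---|---|---|---|---|
| 2 | 1 | $F^{\otimes2}\otimes S^4E$ | $\det h\det g$ | $(s^{-2},s)$ |
| 3 | 1 | $F\otimes S^3E$ | $\det h\det g$ | $(s^{-3},s)$ |
| 4 | 2 | $F\otimes S^2E$ | $\det h\det g$ | $(s^{-2},s)$ |
| 5 | 5 | $\Lambda^2F\otimes E$ | $(\det h)^2\det g$ | $(s,s^{-2})$ |

The group $Z$ acts trivially on $V$. Put $\widetilde G=\ker\chi$, $G=\widetilde G/Z$ and $\widehat G=\mathcal G/Z$. The group $\widetilde G$ is special. The group $G$ is connected and semisimple, with Lie algebra $\mathfrak g=\mathfrak{sl}(F)\oplus\mathfrak{sl}(E)$. In all four cases,
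$$\dim V=\dim G+2,\qquad\det V=\chi^{10}.\tag{3.1}$$
The Bruhat decomposition gives
$$\gamma:=[G]\mathbf L^{-\dim G}=\prod_{i=2}^{\dim F}(1-\mathbf L^{-i})\prod_{i=2}^{n}(1-\mathbf L^{-i}).$$

Let $W=\mathbf A^2$, with coordinates $(A,B)$ and with the action $s\cdot(A,B)=(s^4A,s^6B)$ of $\mathbf G_m$. It is the union of $W^{\rm sm}=\{\Delta\ne0\}$, of $W^{\rm nod}=\{\Delta=0\}\setminus\{0\}$, and of the origin. Let $J\to W$ be the group scheme given by the smooth locus of the projective curve $y^2=x^3+Ax+B$.

Map this curve to $\mathbf P^{n-1}$ by the first $n$ of the functions $1,x,y,x^2,xy$. The corresponding *Weierstrass model* $\kappa(A,B)\in V$ is given, for $n=2,3,4$, by
$$x_1x_2^3+Ax_1^3x_2+Bx_1^4,\qquad x_1x_3^2-x_2^3-Ax_1^2x_2-Bx_1^3,$$
$$(x_1x_4-x_2^2,\ \ x_3^2-x_2x_4-Ax_1x_2-Bx_1^2).$$
For $n=5$ it is the alternating matrix
$$\begin{pmatrix}0&-Ax_2-Bx_1&x_5&x_4&x_3\\&0&x_4&x_3&x_2\\&&0&-x_2&0\\&&&0&x_1\\&&&&0\end{pmatrix}.$$

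By the *quadrics* of a model we mean its two components if $n=4$, and its five $4\times4$ Pfaffians if $n=5$. The quadrics of $\kappa(w)$ are linearly independent for every $w\in W$.

There is a cocharacter $\rho$ of $\mathcal G$ such that
$$\chi(\rho(s))=s,\qquad\rho(s)\kappa(w)=\kappa(s\cdot w).$$
For $n\le4$, let $g$ be diagonal with the first $n$ of the entries $1,s^{-2},s^{-3},s^{-4}$, and take $h=s^3$, $s^6$ or $\mathrm{diag}(s^4,s^6)$ respectively. For $n=5$, take $h=\mathrm{diag}(s^4,s^3,s^2,s,1)$ and $g=\mathrm{diag}(s^{-1},s^{-3},s^{-4},s^{-5},s^{-6})$.

We use the following classical invariant theory, for which we refer to [Fi] and [BS1]–[BS4].

**Fact 3.1.**

1. *The quotient $V/\!/G$ is given by a morphism $\pi:V\to W$ with $\pi\circ\kappa=\mathrm{id}$ and $\pi(gv)=\chi(g)\cdot\pi(v)$ for $g\in\mathcal G$.*
2. *For $w\in W^{\rm sm}$, the fibre $\pi^{-1}(w)$ is a single $G$-orbit. The stabiliser of $\kappa(w)$ in $G$ maps isomorphically onto the subgroup $J_w[n]$ of $\mathrm{PGL}(E)$ formed by the translations by $n$-torsion points.*

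We put $V^{\rm sm}=\pi^{-1}(W^{\rm sm})$.

### 3.2. The regular locus

For $n=2$, the next proposition appears in [HLN].

**Proposition 3.2.** *The morphism $a:G\times W\to V$ given by $(g,w)\mapsto g\kappa(w)$ is étale. The stabiliser $I\subset G\times W$ of $\kappa$ is $\mathbf G_m$-equivariantly isomorphic to $J[n]$.*

*Proof.* Let $j(w)$ be the determinant of the differential of $a$ at $(1,w)$. It is non-zero on $W^{\rm sm}$ by Fact 3.1. We have
$$\rho(s)\,a(g,w)=a\big(\rho(s)g\rho(s)^{-1},\,s\cdot w\big).$$
The determinant of $\rho(s)$ is $s^{10}$ on $V$ and $1$ on $\mathfrak g$, and the determinant of $s$ on $W$ is $s^{10}$. So $j$ is $\mathbf G_m$-invariant, hence constant, and $a$ is étale.

Thus $I$ and $J[n]$ are separated étale group schemes over $W$ which agree over $W^{\rm sm}$. Both embed into the direct image of their common restriction to $W^{\rm sm}$. The local monodromy group is generated by a transvection along $W^{\rm nod}$, and is $\mathrm{SL}_2(\mathbf Z/n)$ at the origin. The stalks of the direct image there have orders $n$ and $1$, as do those of $J[n]$. So the direct image is $J[n]$, and $I\subset J[n]$.

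Conversely, let $\tau$ be a local section of $J[n]$. Over $W^{\rm sm}$ it gives a map to $G$, and we must extend this map. Translation by $\tau$ acts on the whole Weierstrass curve and preserves the linear system, so the induced map to $\mathrm{PGL}(E)$ extends. For $n=4,5$, this extension preserves the span of the quadrics, by continuity. Since the quadrics are everywhere independent, the induced map to $\mathrm{PGL}(F)$ extends as well. As $G\to\mathrm{PGL}(F)\times\mathrm{PGL}(E)$ is finite, the map to $G$ extends, and it fixes $\kappa$ by continuity. ∎

Let $V^{\rm reg}$ be the image of $a$, and put $V^{\rm nod}=V^{\rm reg}\cap\pi^{-1}(W^{\rm nod})$. The proposition identifies $[V^{\rm reg}/\widehat G]$ with the classifying stack of $J[n]$ over $[W/\mathbf G_m]$. It also gives, for every $v\in V^{\rm reg}$, an exact sequence
$$0\to\mathfrak g\xrightarrow{X\mapsto Xv}V\xrightarrow{\ d\pi_v\ }\mathbf C^2\to0.\tag{3.2}$$

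### 3.3. Closed orbits

Call a subgroup of $\widehat G$ *irreducible* if it preserves no non-zero proper subspace of $E$ or of $F$. Such a subgroup lies in no proper parabolic subgroup. By Schur's lemma, it has no non-zero invariants in $\mathfrak g$.

**Lemma 3.3.**

1. *For $v\in V^{\rm sm}$, the stabiliser $G_v$ is irreducible.*
2. *In any representation of $\widehat G$, a vector fixed by a compact irreducible subgroup has a closed $G$-orbit.*

*Proof.* Two generators of $J_w[n]$ lift to elements of $\mathrm{GL}(E)$ whose commutator is a primitive $n$-th root of unity $\zeta$ [Mu]. Taking determinants on an invariant subspace of dimension $k$ gives $\zeta^k=1$, so $k$ is $0$ or $n$.

For $n=4,5$, the projective action on $F$ is dual to the action on the span of the quadrics, where the commutator is $\zeta^2$. Since $\zeta^2$ has order $\dim F$, the same argument applies.

For the second statement, let $u$ be the vector. Choose a maximal compact subgroup containing the given one, and a Hermitian norm invariant under it. The differential of $g\mapsto\|gu\|^2$ at the identity of $G$ is invariant under the given subgroup, so it vanishes. The orbit is then closed by the theorem of Kempf and Ness [KN]. ∎

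The next lemma is a form of the smoothness of Hessenberg varieties proved by Goresky, Kottwitz and MacPherson [GKM].

**Lemma 3.4.** *Let $V'\subset V$ be a subspace whose annihilator lies in the $G$-nullcone of $V^*$. Then $\mathfrak gv+V'=V$ for every $v\in V^{\rm sm}$.*

*Proof.* By (3.2), a linear form vanishing on $\mathfrak gv$ factors through $d\pi_v$, and is therefore fixed by $G_v$. Its orbit is closed by Lemma 3.3. If it also lies in the nullcone, it is zero. ∎

### 3.4. Local densities

For plane cubics, a closely related computation was carried out by Bergh [Be], using the classification of singular cubics.

**Proposition 3.5.** *In $\widehat{\mathscr M}$, we have $[V^{\rm sm}]=[G][W^{\rm sm}]$ and $[V^{\rm nod}]=[G][W^{\rm nod}]$.*

*Proof.* The map $G\times W^{\rm sm}\to V^{\rm sm}$ is finite étale. Over each point of $W^{\rm sm}$, it is the quotient of the connected group $G$ by a finite group of translations. It therefore induces an isomorphism on rational cohomology with compact supports. The same holds over $W^{\rm nod}$. Both identities thus hold after applying $HD$, and it suffices to show that $[V^{\rm sm}]$ and $[V^{\rm nod}]$ lie in $\mathscr T$. By Lemma 2.2 applied to $\pi^{-1}(0)$, we may replace $V^{\rm sm}$ here by $\pi^{-1}(W^{\rm nod})$.

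Let $u\in V$ be the model of the $n$-gon, given for $n=2,3,4,5$ by
$$x_1^2x_2^2,\qquad x_1x_2x_3,\qquad(x_1x_3,\,x_2x_4),\qquad\sum_{i\in\mathbf Z/5}(e_{i-1}\wedge e_{i+1})\otimes x_i,$$
where $(e_i)$ is a basis of $F$. We claim that its stabiliser $H\subset\mathcal G$ is isomorphic to $T\rtimes D_n$.

If $(h,g)\in H$, then $g$ preserves the locus defined by $u$, which is a pair of coordinate points or a cycle of $n$ coordinate lines. So $g$ is monomial, with a dihedral underlying permutation.

- For $n=3,4$, every such $g$ occurs, and it determines $h$.
- For $n=2$, every such $g$ occurs, and $h=\pm(\det g)^{-1}$.
- For $n=5$, the Pfaffians of $u$ are monomials, which $g$ permutes up to scalars. So $h$ is monomial too, and it preserves the pentagon with edges $\{i-1,i+1\}$. Every such $h$ occurs, and it determines $g$.

This proves the claim.

The maximal compact subgroup $\mathrm U(1)^n\rtimes D_n$ of $H$ has irreducible image in $\widehat G$, so $Gu$ is closed. Hence $\pi(u)\ne0$. Since $G_u$ is infinite, $\pi(u)\in W^{\rm nod}$.

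The curve $W^{\rm nod}$ is a single $\mathcal G$-orbit, with stabiliser $\chi^{-1}(\pm1)$. Apply Luna's slice theorem [Lu] to the action of this stabiliser on the fibre of $\pi$ through $u$. We obtain
$$\pi^{-1}(W^{\rm nod})\simeq\mathcal G\times^H\mathcal N,$$
where $\mathcal N$ is the nullcone of the slice representation of $H$. As $\mathcal G$ is special, this variety has class $[\mathcal G][\mathcal N/H]$. The nullcone is a union of weight strata, so this class lies in $\mathscr T$ by Lemma 2.3.

Finally, $V^{\rm nod}$ is an open $\mathcal G$-orbit in $\pi^{-1}(W^{\rm nod})$. It corresponds to a finite union of open $T$-orbits in $\mathcal N$. A $T$-orbit which is open in a weight stratum is the whole stratum: the weight spaces involved must be lines, and the orbit is then a coset of a dense closed subgroup of a torus. So Lemma 2.3 applies to $V^{\rm nod}$ as well. ∎

Let $\Omega_W\subset W\times W$ be the set of $1$-jets along which $\Delta$ vanishes to order at most $1$. Let $\Omega_W^\infty$ be the subset where the order is exactly $1$. Let $\Omega_V$ and $\Omega_V^\infty$ be the sets of jets based in $V^{\rm reg}$ which $\pi$ maps to $\Omega_W$ and to $\Omega_W^\infty$ respectively.

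**Corollary 3.6.** *Put $\delta^\infty=(\mathbf L-1)^2\mathbf L^{-3}$. Then*
$$[\Omega_W]=\delta\,\mathbf L^4,\quad[\Omega_W^\infty]=\delta^\infty\mathbf L^4,\quad[\Omega_V]=\gamma\delta\,\mathbf L^{2\dim V},\quad[\Omega_V^\infty]=\gamma\delta^\infty\mathbf L^{2\dim V}.$$

*Proof.* We have $[W^{\rm sm}]=\mathbf L^2-\mathbf L$ and $[W^{\rm nod}]=\mathbf L-1$. Above a point of $W^{\rm sm}$ or $V^{\rm sm}$, every tangent vector is allowed. Above a point of $W^{\rm nod}$ or $V^{\rm nod}$, the allowed vectors form the complement of a hyperplane, by (3.2). No other base point is allowed. The formulas now follow from Proposition 3.5. ∎

## 4. Selmer spaces

In this section we study the monodromy of Selmer elements, and then cut the Selmer space into pieces indexed by bundles on $\mathbf P^1$.

### 4.1. Monodromy

A point $w\in\mathscr W_d$ defines a morphism $\mathbf P^1\to[W/\mathbf G_m]$, and we still denote by $J[n]$ the pullback of $J[n]$. All singular fibres have type $\mathrm I_1$. So $J[n]$ is the direct image of its restriction to any dense open subset, and the groups of points of the elliptic curve over the completions of $\mathbf C(t)$ are divisible. The Selmer group is therefore $H^1(\mathbf P^1,J[n])$.

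After a change of coordinate, we may assume that $\Delta$ does not vanish at infinity. Let $C\subset\mathbf A^1$ be the complement of its zeroes, so that $w$ gives a map $C\to W^{\rm sm}$. Recall that $\pi_1(W^{\rm sm})$ is the braid group on three strands. Its two standard generators are conjugate, and they act on $M=(\mathbf Z/n)^2$ as the transvections along two basis vectors.

**Lemma 4.1.** *The morphism $\pi_1(C)\to\pi_1(W^{\rm sm})$ is surjective.*

*Proof.* As $w$ varies, the curves $C$ form a topological fibre bundle. Its total space is Zariski open in the product of $W^{\rm sm}$ with an affine space, and the evaluation map is the first projection. So its fundamental group surjects onto $\pi_1(W^{\rm sm})$, and the image of $\pi_1(C)$ is normal. This image contains a conjugate of a standard generator, because $\Delta$ has a simple zero. ∎

In particular $H^0(\mathbf P^1,J[m])=0$ for every $m$. The Selmer space $\mathscr S_{n,d}$ is the finite étale cover attached to the local system $w\mapsto H^1(\mathbf P^1,J[n])$, as in [La]. Since torsors have no automorphisms, it is a fine moduli space for $J[n]$-torsors.

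For $m\mid n$, the exact sequence $0\to J[m]\to J[n]\to J[n/m]\to0$ identifies $\mathscr S_{m,d}$ with the $m$-torsion in $\mathscr S_{n,d}$. Hence
$$\mathscr S_{n,d}=\coprod_{m\mid n}\mathscr S^*_{m,d},\qquad\mathscr S^*_{1,d}=\mathscr W_d.\tag{4.1}$$
Let $\ell$ be the prime dividing $n$. A torsor $\xi$ has exact order $n$ if and only if the $J[\ell]$-torsor $\bar\xi=\xi/J[n/\ell]$ is non-trivial.

**Lemma 4.2.** *If $\xi$ has exact order $n$, the kernel $\Pi$ of $\pi_1(C)\to\pi_1(W^{\rm sm})$ acts transitively on the fibre $X$ of $\xi$ above the base point.*

*Proof.* The group $\Pi$ acts on $X$ through a group of translations $M'\subset M$. By Lemma 4.1, $M'$ is stable under $\mathrm{SL}_2(\mathbf Z/n)$. Suppose that $M'\ne M$. Then $M'\subset\ell M$, so the braid group acts on the affine plane $X/\ell M$.

The torsor $\xi$ has a section near each zero of $\Delta$. Each standard generator therefore has a fixed point, and thus a line of fixed points. These two lines are not parallel, so they meet. This gives a section of $\bar\xi$ over $C$. It extends to $\mathbf P^1$ because $J[\ell]$ is a direct image from $C$, and this is a contradiction. ∎

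### 4.2. Decomposition according to bundles

By Proposition 3.2, the space $\mathscr S_{n,d}$ parametrises triples $(P,\iota,v)$, where:

- $P$ is a $\widehat G$-bundle on $\mathbf P^1$;
- $\iota$ is an isomorphism from the line bundle $\chi_*P$ to $\mathcal O(d)$;
- $v$ is a section of $P\times^{\widehat G}V^{\rm reg}$ with $\pi(v)\in\mathscr W_d$.

A *framing* is a point of the fibre $P_\infty$ which $\iota$ sends to the standard generator of $\mathcal O(d)$ at infinity. Framings form a $G$-torsor, whose restriction to $\mathscr S^*_{n,d}$ is $\mathscr S^{\rm fr}_{n,d}$.

By Grothendieck's theorem [Gr], the pairs $(P,\iota)$ are classified by the set $\Lambda_d$ of dominant cocharacters $\lambda$ of $\widehat G$ with $\langle\chi,\lambda\rangle=d$. Let $V_\lambda$ and $\mathfrak g_\lambda$ be the vector bundles associated with $V$ and $\mathfrak g$. They are sums of line bundles whose degrees are the weights of $\lambda$. By (3.1), $\deg V_\lambda=10d$. Let $|\lambda|$ be the largest weight of $\lambda$ on $\mathfrak g$.

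We write $\lambda$ as the sum of a rational cocharacter $\bar\lambda$ of $G$ and a rational central cocharacter. The weights of $\lambda$ on $V$ are then the numbers
$$\frac{10d}{\dim V}+\langle\varpi,\bar\lambda\rangle,\tag{4.2}$$
where $\varpi$ runs over the weights of $G$ on $V$.

Lifting $\lambda$ to $\mathcal G$ gives a pair of vector bundles $(\mathcal F,\mathcal E)$, well defined up to a twist by $Z$. We put
$$a_\lambda=\frac{[\mathrm{Aut}\,\mathcal F]\,[\mathrm{Aut}\,\mathcal E]}{(\mathbf L-1)^2}.$$
This is a monic polynomial in $\mathbf L$, and its degree satisfies
$$\deg a_\lambda=h^0(\mathfrak g_\lambda)\ge\dim G+\max(0,|\lambda|-1).\tag{4.3}$$

Let $U_\lambda\subset H^0(V_\lambda)$ be the open set of sections $v$ with values in $V^{\rm reg}$ such that $\pi(v)\in\mathscr W_d$. Let $U^*_\lambda$ be the locus of those giving an element of exact order $n$. It is open and closed in $U_\lambda$, so it is either empty or equal to $U_\lambda$.

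**Proposition 4.3.** *We have*
$$[\mathscr S^{\rm fr}_{n,d}]=[G]\sum_{\lambda\in\Lambda_d}\frac{[U^*_\lambda]}{a_\lambda},$$
*where almost all terms vanish. The same holds after restriction to $\mathscr W_d^\infty$.*

*Proof.* The isomorphism type of $P$ defines a finite stratification of $\mathscr S^{\rm fr}_{n,d}$. Let $\widetilde A_\lambda$ be the kernel of $\chi$ on $\mathrm{Aut}\,\mathcal F\times\mathrm{Aut}\,\mathcal E$. The automorphism group of $(P,\iota)$ is $\widetilde A_\lambda/Z$. The stratum indexed by $\lambda$ is therefore the quotient stack
$$(G\times U^*_\lambda)/(\widetilde A_\lambda/Z)=(\widetilde G\times U^*_\lambda)/\widetilde A_\lambda.$$
The group $\widetilde A_\lambda$ is an extension of a Levi subgroup of $\widetilde G$ by a unipotent group, so it is special. Its class is $(\mathbf L-1)a_\lambda$, while $[\widetilde G]=(\mathbf L-1)[G]$. ∎

**Lemma 4.4.** *If $V_\lambda$ is globally generated, then $U^*_\lambda=U_\lambda$.*

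*Proof.* Otherwise $U_\lambda$ is non-empty, and the family of torsors $\bar\xi$ over it is trivial. Evaluate at $0\in\mathbf A^1$. The irreducible étale cover
$$(G\times W^{\rm sm})/J[n/\ell]\to V^{\rm sm},$$
which has degree $\ell^2$, then acquires a section over $\{v\in U_\lambda:\ v(0)\in V^{\rm sm}\}$. But this set is dense and open in the product of $V^{\rm sm}$ with an affine space, so the cover remains irreducible over it. ∎

**Lemma 4.5.** *We have $\displaystyle\sum_{\lambda\in\Lambda_d}a_\lambda^{-1}=\frac{n\,\mathbf L^{-\dim G}}{\gamma\,\Phi(\gamma)}$.*

*Proof.* Siegel's formula for vector bundles on $\mathbf P^1$ ([DR], [BD]) states that, for any rank $r$ and degree $e$,
$$\sum_{\mathrm{rk}\,\mathcal E=r,\ \deg\mathcal E=e}\frac{\mathbf L-1}{[\mathrm{Aut}\,\mathcal E]}=\mathbf L^{1-r^2}\prod_{i=2}^r\frac1{(1-\mathbf L^{-i})(1-\mathbf L^{1-i})}.$$
Up to twisting by $Z$, exactly $n$ pairs $(\deg\mathcal F,\deg\mathcal E)$ satisfy $\langle\chi,\lambda\rangle=d$. For each of them, we multiply the formulas for $\mathcal F$ and for $\mathcal E$. ∎

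## 5. Unstable bundles

We now show that the stratum of $\mathscr S^*_{n,d}$ indexed by $\lambda$ has codimension growing linearly with $|\lambda|$, uniformly in $d$.

**Proposition 5.1.** *Let $\lambda\in\Lambda_d$ be such that $U^*_\lambda\ne\varnothing$, and put $N=\dim G+\dim V$. Then*
$$h^0(V_\lambda)-h^0(\mathfrak g_\lambda)\le10d+3-2^{-N}|\lambda|.$$

*Proof.* Choose $v\in U^*_\lambda$ and put $w=\pi(v)$. After a change of coordinate, we may assume that $\Delta(w)$ does not vanish at infinity. Put $\mathcal W=\mathcal O(4d)\oplus\mathcal O(6d)$. By (3.2), the section $v$ gives an exact sequence of vector bundles
$$0\to\mathfrak g_\lambda\to V_\lambda\to\mathcal W\to0 .$$
Let $r$ be the dimension of the cokernel of $H^0(V_\lambda)\to H^0(\mathcal W)$. Then $h^0(V_\lambda)-h^0(\mathfrak g_\lambda)=10d+2-r$. We assume that $|\lambda|>2^N(r+1)$ and derive a contradiction.

*Step 1: a bound on degrees.* For $m\ge0$, let $V_m\subset V$ be the sum of the weight spaces of $\lambda$ with weight at least $-m$. Let $\mathcal V_m\subset V_\lambda$ be the corresponding subbundle. All global sections of $V_\lambda$, and in particular $v$, lie in $\mathcal V_0$.

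By (4.2), all weights of $\bar\lambda$ on the annihilator of $V_m$ are positive. So this annihilator lies in the nullcone, and Lemma 3.4 applies to $V_m$.

Let $\mathcal K_m\subset\mathfrak g_\lambda$ be the kernel of $\mathcal V_m\to\mathcal W$. We claim that
$$\text{every line bundle quotient of }\mathcal K_m\text{ has degree at least }-m-r-1.\tag{5.1}$$

By Lemma 3.4, the image $\mathcal I$ of $\mathcal V_0$ in $\mathcal W$ has finite colength. Both $\mathcal V_0$ and $\mathcal I$ are globally generated, so their $H^1$ vanishes. It follows that
$$r=\mathrm{length}(\mathcal W/\mathcal I)+h^1(\mathcal K_0).$$
In particular, the summands of $\mathcal K_0$ have degree at least $-r-1$.

The quotient $\mathcal K_m/\mathcal K_0$ is the kernel of $\mathcal V_m/\mathcal V_0\to\mathcal W/\mathcal I$. It thus has colength at most $r$ in a sum of line bundles of degree at least $-m$. So its summands have degree at least $-m-r$, and (5.1) follows.

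*Step 2: choice of a parabolic subgroup.* The cocharacter $\lambda$ has at most $N$ weights on $\mathfrak g\oplus V$. Hence there is an integer $m=2^j(r+1)$, with $0\le j\le N$, such that no weight lies in $[-2m,-m)$.

Let $\mathfrak q\subset\mathfrak g$ be the sum of the weight spaces with weight at least $-m$. By the choice of $m$, it is a subalgebra and it preserves $V_m$. It contains a Borel subalgebra, and it is proper because $|\lambda|>m$. Let $Q\subsetneq G$ be the corresponding parabolic subgroup.

The summands of $\mathfrak g_\lambda$ complementary to $\mathfrak q$ have degree less than $-2m\le-m-r-1$. By (5.1), the sheaf $\mathcal K_m$ maps to zero in each of them. Trivialise all the bundles over $\mathbf A^1$. For general $t$ we then obtain
$$\{X\in\mathfrak g:\ Xv(t)\in V_m\}=\mathfrak q.\tag{5.2}$$

*Step 3: a finite étale cover.* Consider the proper $G$-equivariant morphism
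$$f:G\times^QV_m\to V,\qquad[g,y]\mapsto gy.$$
By Lemma 3.4, it is smooth above $V^{\rm sm}$. By (5.2), its differential is injective at the point $[1,v(t)]$ for general $t$. Its source is smooth and connected, so $f$ is finite étale above $V^{\rm sm}$.

*Step 4: monodromy.* We use the notation of section 4.1, with base point $t_0\in C$. Let $c:[0,1]\to C$ be a loop whose class lies in $\Pi$. The torsor defined by $v$ is the pullback of the cover $a$. We lift $c$ to this torsor, which gives a path $g(\tau)$ in $G$ with
$$g(\tau)\,\kappa\big(w(c(\tau))\big)=v(c(\tau)).$$
The path $\tau\mapsto g(\tau)^{-1}[1,v(c(\tau))]$ is a lift through $f$ of the loop $\kappa\circ w\circ c$. This loop is null-homotopic in $V^{\rm sm}$, so the lift is closed by Step 3. This means that $g(1)g(0)^{-1}\in Q$.

By Lemma 4.2, the element $g(1)g(0)^{-1}$ runs over the whole stabiliser $G_{v(t_0)}$ as $c$ varies. So this stabiliser lies in $Q$, which contradicts Lemma 3.3. ∎

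## 6. Proof of the main theorems and their corollary

### 6.1. Proof of Theorem 2

By (4.2), there is an $\eta>0$ such that all summands of $V_\lambda$ have degree at least $d/10$ whenever $|\lambda|\le\eta d$. For these $\lambda$ we have $U^*_\lambda=U_\lambda$ by Lemma 4.4.

The set $U_\lambda$ consists of the sections all of whose $1$-jets lie in $\Omega_V$. For large $d$, Lemma 2.1 and Corollary 3.6 give, uniformly for $|\lambda|\le\eta d$,
$$[U^*_\lambda]=\mathbf L^{\dim G+10d+2}\Big(\gamma\,\Phi(\gamma)\,\delta\,\Phi(\delta)+O(\mathbf L^{-d/30})\Big).\tag{6.1}$$
In the same way,
$$[\mathscr W_d]=\mathbf L^{10d+2}\Big(\delta\,\Phi(\delta)+O(\mathbf L^{-d/30})\Big).\tag{6.2}$$

For $|\lambda|>\eta d$, Proposition 5.1 shows that
$$[U^*_\lambda]/a_\lambda=O(\mathbf L^{10d+3-2^{-N}\eta d}).$$
By (4.3), the same $\lambda$ contribute $O(\mathbf L^{1-\dim G-\eta d})$ to the sum in Lemma 4.5.

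We now insert (6.1) into Proposition 4.3 and apply Lemma 4.5. The factors $\gamma\Phi(\gamma)$ cancel, and for some $\epsilon>0$ we get
$$\frac{[\mathscr S^{\rm fr}_{n,d}]}{[G]}=\mathbf L^{10d+2}\Big(n\,\delta\,\Phi(\delta)+O(\mathbf L^{-\epsilon d})\Big).\tag{6.3}$$

Over $\mathscr W_d^\infty$, we impose the conditions $\Omega_V^\infty$ and $\Omega_W^\infty$ at infinity instead. This replaces $\delta\,\Phi(\delta)$ by $\delta^\infty\Phi(\delta)$ in (6.1), (6.2) and (6.3). Both constants are units in $\mathscr T$. Hence $[\mathscr W_d]$ and $[\mathscr W_d^\infty]$ are invertible for large $d$, and the theorem follows on dividing (6.3) by (6.2) and shrinking $\epsilon$. ∎

### 6.2. Proof of Theorem 1

We show that the $G$-torsor of framings is trivial over every point of $\mathscr S^\infty_{n,d}$ with values in a field $K$. At such a point, the torsor is induced from a torsor under $I_w\subset G_K$, for some $w\in W^{\rm nod}(K)$. Let $\widetilde I\subset\widetilde G_K$ be the preimage of $I_w$.

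Translations fix the node of the Weierstrass curve. So $\widetilde I$ preserves a $K$-rational line in $E^*$. The resulting character has weight $\pm1$ on $Z$ if $n\le4$, and weight $\pm2$ if $n=5$. In the latter case, the character $\det h$ has weight $5$ on $Z$.

In all cases, $\widetilde I$ thus has a character of weight $1$ on $Z$, and the kernel of this character is a lift of $I_w$ to $\widetilde G_K$. The torsor of framings therefore comes from a $\widetilde G$-torsor, which is trivial because $\widetilde G$ is special.

By spreading out and noetherian induction, we obtain
$$[\mathscr S^{{\rm fr},\infty}_{n,d}]=[G]\,[\mathscr S^{*,\infty}_{n,d}].$$
Theorem 2 then gives $[\mathscr S^{*,\infty}_{n,d}]/[\mathscr W_d^\infty]=n+O(\mathbf L^{-\epsilon d})$. It remains to sum over the divisors of $n$, using (4.1). ∎

### 6.3. Proof of Corollary 3

The Hodge–Deligne polynomial is multiplicative in torsors under $G$. Indeed, the quotient map by a Borel subgroup is Zariski locally trivial, and the associated flag bundle satisfies the Leray–Hirsch theorem with rational coefficients. Applying $HD$ to (6.3) therefore shows that
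$$HD(\mathscr S^*_{n,d})-n\,(uv)^{10d+2}\,\mathfrak c(uv)$$
involves only monomials $u^pv^q$ with $p,q\le(10-\epsilon)d+2$. By (6.2), the same is true for $n=1$. We conclude by (4.1), after shrinking $\epsilon$. ∎
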